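\documentclass[a4paper,12pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{parskip}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand*{\eps}{\varepsilon}
\newcommand*{\cI}{\mathcal{I}}
\DeclareMathOperator{\Ex}{Ex}

\title{A short proof of a sharp bound for acyclic matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Gishboliner and Li recently showed that an \(n\times n\) zero--one matrix avoiding a fixed
acyclic pattern \(P\) has at most \(n^{1+O_P(1/\log\log n)}\) ones. We give a short elementary
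proof of their theorem, which improves the bound to
\[
    n2^{O_P(\sqrt{\log n})}.
\]
This establishes the strong form of the Pach--Tardos conjecture, as reformulated by Pettie and
Tardos. For some patterns it is sharp up to the constant in the exponent.
\end{abstract}

\section{Introduction}\label{sec:introduction}

A zero--one matrix \(M\) \emph{contains} a zero--one pattern \(P\) if some submatrix of \(M\),
of the same dimensions as \(P\), has a 1 wherever \(P\) does. The extremal number
\(\Ex(n,P)\) is the largest number of ones that an \(n\times n\) matrix can have without
containing \(P\).

A matrix with \(s\) rows and \(t\) columns can be read as an \(s\times t\) \emph{ordered
bipartite graph}. Its vertices are the rows and the columns, each in their natural order, and
its edges are the ones. A copy of one such graph in another must send rows to rows and columns
to columns, preserving both orders. Patterns whose graph has no cycle are called
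\emph{acyclic}.

Excluding an unordered forest forces a graph to have linearly many edges, and it is an old
question how much of this survives in the ordered setting. Following work of
F\"uredi~\cite{Furedi1990} on unit distances, F\"uredi and Hajnal~\cite{FurediHajnal1992}
suggested the bound \(\Ex(n,P)=O(n\log n)\) for acyclic \(P\). Pach and
Tardos~\cite{PachTardos2006} conjectured the more generous bound \(n(\log n)^{O_P(1)}\) and
verified it for many patterns.

Both predictions turned out to be false. The first was refuted by Pettie~\cite{Pettie2011},
and the second by Pettie and Tardos~\cite{PettieTardos2025}, who found acyclic patterns with
\(\Ex(n,P)\geq n2^{\Omega(\sqrt{\log n})}\). They put forward two replacements
\cite[Conjecture~4.1]{PettieTardos2025}: a weak one, that \(\Ex(n,P)\leq n^{1+o(1)}\) for all
acyclic \(P\), and a strong one, that \(\Ex(n,P)\leq n2^{O_P(\sqrt{\log n})}\). Earlier,
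Kor\'andi, Tardos, Tomon and Weidert~\cite{KTTW2019} had obtained bounds of the form
\(n2^{O((\log n)^{c})}\), with \(c=c(P)<1\), for the so-called vertically degenerate patterns.
The weak form was settled by Gishboliner and Li~\cite{GL2026}, with the bound
\(n^{1+O_P(1/\log\log n)}\). To our knowledge, theirs is the only previous work that gives an
almost linear bound for all acyclic patterns.

Some classes of patterns admit much smaller bounds. The best known example is the linear bound
of Marcus and Tardos~\cite{MarcusTardos2004} for permutation matrices. The survey of
Tardos~\cite{Tardos2019} describes the wider area, and Geneson and
Pettie~\cite{GenesonPettie2026} give a current account of the growth rates known to occur.

Here we give a simpler proof of the Gishboliner--Li theorem, which also yields the strong form
of the conjecture.

\begin{thm}\label{thm:main}
    Given integers \(s,t\geq1\), there is a constant \(C=C(s,t)>0\) with the following property.
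    If \(n\geq2\) and \(G\) is an \(n\times n\) ordered bipartite graph with
    \[
        e(G)\geq n2^{C\sqrt{\log n}},
    \]
    then every \(s\times t\) ordered bipartite tree has a copy in \(G\).
\end{thm}

In particular, for any \(\eps>0\), the conclusion holds whenever \(e(G)\geq n^{1+\eps}\) and
\(n\geq n_0\), where
\[
    n_0:=2^{\lceil (C/\eps)^2\rceil}\leq 2^{2^{2C/\eps}}.
\]
This recovers \cite[Theorem~1.1]{GL2026}, including its bound on \(n_0\). Since every forest in
a complete bipartite graph extends to a spanning tree, we also obtain the matrix version.

\begin{cor}
    If \(P\) is acyclic, then \(\Ex(n,P)\leq n2^{O_P(\sqrt{\log n})}\).
\end{cor}

By the examples in \cite{PettieTardos2025}, the exponent \(\sqrt{\log n}\) cannot be replaced
by a function of smaller order.

The proof in \cite{GL2026} bounds the entropy of a tree-indexed random walk. This calls for a
subgraph whose degrees are almost perfectly balanced on both sides, which is built by two
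rounds of splitting and edge deletion, followed by a further entropy argument. Our proof needs
no entropy, random walk or balanced subgraph. It treats rows and columns alike, and its main
step looks at one neighborhood at a time.

Several ingredients come from earlier work. From \cite{GL2026} we keep the nested interval
partitions, the plan of giving each vertex of the tree its own interval, and the idea that many
successive splittings of one side can pay for the choice of intervals on the other. Embeddings
that respect intervals, and the distinction between concentrated and spread-out rows, appear
already in \cite{KTTW2019}. The reweighting in Section~\ref{sec:proof-main-lemma} is an
instance of the multiplicative weights method, in the tradition of Erd\H{o}s and
Selfridge~\cite{ErdosSelfridge1973} and Littlestone and Warmuth~\cite{LittlestoneWarmuth1994}.
No result from these papers is used in the proof.

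\section{Preliminaries}\label{sec:preliminaries}

Logarithms are binary, \([m]:=\{1,\dots,m\}\), and \(N(v)\) is the neighborhood of \(v\) in
\(G\). For sets of integers, \(X<Y\) means that every element of \(X\) is smaller than every
element of \(Y\). Enlarging the tree if necessary, we may assume in Theorem~\ref{thm:main} that
\(s=t\geq2\). For the rest of the paper, fix \(t,n\geq 2\) and put
\[
    \ell:=\big\lceil\sqrt{\log n}\,\big\rceil,\qquad d:=2^{\ell},\qquad \delta:=t^{-2t-1}.
\]
As \(d^\ell\geq n\), we may regard the set \(U\) of rows and the set \(V\) of columns of \(G\)
as subsets of two separate copies of \([d^\ell]\).

For \(0\leq h\leq\ell\), cut \([d^\ell]\) into consecutive intervals of length \(d^h\), and call
these the \emph{blocks of height \(h\)}. A block of height \(0\) is a single point. A block of
height \(h\geq1\) consists of \(d\) blocks of height \(h-1\), its \emph{children}.

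\begin{defi}[frame]
    A \emph{frame} is a partition of a block of positive height into \(t\) nonempty intervals
    \(Z_1<\dots<Z_t\), each of which is a union of children of that block. The frame
    \emph{covers} the points of the block.
\end{defi}

\begin{fact}\label{fact:frames}
    Each point of \([d^\ell]\) is covered by at most \(2^{t\ell}\) frames.
\end{fact}

Indeed, there are \(\ell\leq d\) choices for the block and at most \(d^{t-1}\) choices for the
cuts.

For a frame \(J=(Z_1,\dots,Z_t)\), a set \(S\subseteq[d^\ell]\) and a nonnegative function
\(f\) defined on \(S\), write
\[
    A_J(f,S):=\frac1t\sum_{p=1}^t\ \max_{z\in S\cap Z_p}f(z),
\]
where a maximum over the empty set is \(0\). Passing to a subset of \(S\) cannot increase this
quantity.

\section{The main lemmas}\label{sec:main-lemmas}

The usual way to find an unordered tree is to delete vertices of small degree and embed
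greedily in what is left. Our first lemma does the same relative to a pair of frames. If the
tree is absent, then every vertex is deleted quickly, and the deletion times give weights under
which each vertex is slightly heavier than its neighbors, in the sense of the averages just
defined. This takes the place of the entropy inequality in \cite[Lemma~3.3]{GL2026}.

\begin{lem}\label{lem:embedding}
    Let \(T\) be a \(t\times t\) ordered bipartite tree, and suppose that \(G\) has no copy of
    \(T\). Then for every two frames \(I,J\) there is a function
    \(w=w_{I,J}\colon U\cup V\to(0,1)\) such that, for all \(x\in U\) and \(y\in V\),
    \begin{equation}\label{eq:weights}
        A_J(w,N(x))\leq(1-\delta)\,w(x)
        \qquad\text{and}\qquad
        A_I(w,N(y))\leq(1-\delta)\,w(y).
    \end{equation}
\end{lem}

\begin{proof}
    Place \(I=(X_1,\dots,X_t)\) on the rows and \(J=(Y_1,\dots,Y_t)\) on the columns. The parts
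    \emph{opposite} a row are \(Y_1,\dots,Y_t\), and those opposite a column are
    \(X_1,\dots,X_t\). Set \(R_0:=U\cup V\). For \(r\geq1\), let \(R_r\) consist of those
    \(v\in R_{r-1}\) for which \(N(v)\cap R_{r-1}\) meets all \(t\) parts opposite \(v\).

    We claim that \(R_{2t}\) is empty. Otherwise, by symmetry, we may assume that it contains a
    row, so that \(R_{2t-1}\) contains a column in \(Y_1\). Let \(a_1<\dots<a_t\) be the rows of
    \(T\) and \(b_1<\dots<b_t\) its columns. Root \(T\) at \(b_1\), and send \(b_1\) to the
    column just found. Now move away from the root, sending each \(a_p\) into \(X_p\), each
    \(b_p\) into \(Y_p\), and each vertex of depth \(h\) into \(R_{2t-1-h}\). This is possible
    because \(h\leq2t-1\), and the image of the parent, which lies in \(R_{2t-h}\), has a
    neighbor in \(R_{2t-1-h}\) in every opposite part. The result is an ordered copy of \(T\),
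    a contradiction.

    Hence each vertex \(v\) has a least index \(r(v)\in[2t]\) with \(v\notin R_{r(v)}\). Define
    \[
        w(v):=1-t^{-r(v)}.
    \]
    In one of the parts opposite \(v\), all neighbors \(u\) of \(v\) have \(r(u)\leq r(v)-1\).
    The maximum weight of a neighbor in that part is therefore at most \(1-t^{1-r(v)}\). (This
    number is nonnegative, so the bound also holds if there is no such neighbor.) In each of
    the other \(t-1\) parts, the maximum is at most \(1-t^{-2t}\). The average of the \(t\)
    maxima is thus at most
    \[
        1-t^{-r(v)}-(t-1)t^{-2t-1}\leq w(v)-\delta\leq(1-\delta)\,w(v).\qedhere
    \]
\end{proof}

The factor \(1-\delta\) in \eqref{eq:weights} is a small gain, and it holds only on average.
The second lemma compounds it \(k\) times at a single point, for many weight functions at once.
No graph appears in its statement.

\begin{lem}\label{lem:main}
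    Let \(k\geq0\) be an integer, let \(S\subseteq[d^\ell]\) satisfy \(|S|\geq(2t)^{\ell+k}\),
    and let \(\cI\) be a finite set. Suppose that for each \(I\in\cI\) and each frame \(J\) we
    are given a function \(f_{I,J}\colon S\to[0,\infty)\) with \(A_J(f_{I,J},S)\leq1-\delta\).
    Then there are a point \(y\in S\) and frames \(J_1,\dots,J_k\), each covering \(y\), such
    that
    \[
        \sum_{I\in\cI}\ \prod_{j=1}^k f_{I,J_j}(y)\leq(1-\delta)^k\,|\cI|.
    \]
\end{lem}

Here and below, the frames in a list need not be distinct. We prove Lemma~\ref{lem:main} in the
next section, after deducing the theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
    Suppose that some \(t\times t\) ordered bipartite tree has no copy in \(G\), and fix the
    functions \(w_{I,J}\) given by Lemma~\ref{lem:embedding}. Put
    \[
        k:=t\ell/\delta=t^{2t+2}\ell,\qquad D:=(2t)^{\ell+k},
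    \]
    so that \((1-\delta)^k\,2^{t\ell}\leq e^{-t\ell}\,2^{t\ell}<1\).

    Let \(xy\) be an edge, with \(x\in U\) and \(y\in V\). Say that it \emph{points away from
    \(x\)} if there are frames \(J_1,\dots,J_k\) covering \(y\) such that
    \begin{equation}\label{eq:from x}
        \prod_{j=1}^k\frac{w_{I,J_j}(y)}{w_{I,J_j}(x)}<1
        \qquad\text{for every frame \(I\) covering \(x\)}.
    \end{equation}
    Symmetrically, it \emph{points away from \(y\)} if there are frames \(I_1,\dots,I_k\)
    covering \(x\) such that
    \begin{equation}\label{eq:from y}
        \prod_{i=1}^k\frac{w_{I_i,J}(x)}{w_{I_i,J}(y)}<1
        \qquad\text{for every frame \(J\) covering \(y\)}.
    \end{equation}
    No edge points away from both of its ends. For if we multiply \eqref{eq:from x} over
    \(I=I_1,\dots,I_k\) and \eqref{eq:from y} over \(J=J_1,\dots,J_k\), then all the weights
    cancel and we are left with \(1<1\).

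    On the other hand, at each vertex, fewer than \(D\) edges fail to point away from it. By
    symmetry it is enough to check this for a row \(x\). Let \(S\) be the set of \(y\in N(x)\)
    for which \(xy\) does not point away from \(x\), and let \(\cI\) be the set of frames
    covering \(x\). By \eqref{eq:weights}, the functions
    \[
        f_{I,J}(y):=\frac{w_{I,J}(y)}{w_{I,J}(x)}
    \]
    satisfy \(A_J(f_{I,J},S)\leq1-\delta\). If \(|S|\geq D\), then Lemma~\ref{lem:main} and
    Fact~\ref{fact:frames} give \(y\in S\) and frames \(J_1,\dots,J_k\) covering \(y\) with
    \[
        \sum_{I\in\cI}\ \prod_{j=1}^k\frac{w_{I,J_j}(y)}{w_{I,J_j}(x)}
        \leq(1-\delta)^k\,2^{t\ell}<1.
    \]
    Every summand is then less than \(1\). This is \eqref{eq:from x}, contrary to \(y\in S\).

    Charge each edge to an end from which it does not point away. Each of the \(2n\) vertices
    is charged fewer than \(D\) times, and \(\ell\leq2\sqrt{\log n}\), so
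    \[
        e(G)<2nD=2n\,(2t)^{(t^{2t+2}+1)\ell}\leq n2^{C\sqrt{\log n}}
    \]
    for \(C:=1+2(t^{2t+2}+1)\log(2t)\).
\end{proof}

\section{Proof of Lemma \ref{lem:main}}\label{sec:proof-main-lemma}

We locate \(y\) by shrinking \(S\) step by step, losing a factor of at most \(2t\) each time. A
step either moves to a lower block, which can happen \(\ell\) times, or produces one of the
\(k\) frames. The following observation shows that one of these moves is always available.

\begin{lem}\label{lem:splitting}
    Let \(Q\) be a nonempty subset of a block \(B\) of positive height, and put
    \(\theta:=|Q|/(2t)\). Then some child of \(B\) contains at least \(\theta\) points of
    \(Q\), or some frame partitioning \(B\) has at least \(\theta\) points of \(Q\) in each of
    its parts.
\end{lem}

\begin{proof}
    Suppose that every child has fewer than \(\theta\) points of \(Q\). Group the children into
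    intervals from left to right, closing an interval as soon as it has at least \(\theta\)
    points of \(Q\). A closed interval has fewer than \(2\theta\) such points. So as long as at
    most \(t-1\) intervals have been closed, at least \(2\theta\) points of \(Q\) lie beyond
    them. We can therefore close \(t-1\) intervals and take the rest of \(B\) as the last part.
\end{proof}

When a frame is produced, we move into a part in which the weighted sum of the relevant maxima
is at most its average over all parts. To keep track of the factors collected so far, we allow
a coefficient for each \(I\in\cI\).

\begin{proof}[Proof of Lemma \ref{lem:main}]
    We prove the following statement, for integers \(0\leq h\leq\ell\) and \(m\geq0\), by
    induction on \(h+m\).
    \begin{quote}
        Let \(Q\subseteq S\) lie in a block \(B\) of height \(h\), with \(|Q|\geq(2t)^{h+m}\),
        and let \(c_I\geq0\) for \(I\in\cI\). Then there are \(y\in Q\) and frames
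        \(J_1,\dots,J_m\) covering \(y\) such that
        \[
            \sum_{I\in\cI}c_I\prod_{j=1}^m f_{I,J_j}(y)\leq(1-\delta)^m\sum_{I\in\cI}c_I.
        \]
    \end{quote}
    The lemma is the case \(Q=S\), \(h=\ell\), \(m=k\), with all \(c_I\) equal to \(1\).

    If \(m=0\), any \(y\in Q\) will do. Let \(m\geq1\). Then \(|Q|>1\), so \(h\geq1\) and
    Lemma~\ref{lem:splitting} applies. If some child \(B'\) of \(B\) contains at least
    \((2t)^{h+m-1}\) points of \(Q\), we are done by the induction hypothesis for \(Q\cap B'\),
    with \(h-1\) in place of \(h\).

    Otherwise there is a frame \(J=(Z_1,\dots,Z_t)\) partitioning \(B\) with
    \(|Q\cap Z_p|\geq(2t)^{h+m-1}\) for all \(p\in[t]\). Set
    \[
        c_{I,p}:=c_I\max_{z\in S\cap Z_p}f_{I,J}(z).
    \]
    For each \(I\), the average of \(c_{I,p}\) over \(p\in[t]\) is
    \(c_IA_J(f_{I,J},S)\leq(1-\delta)c_I\). Hence we can fix \(p\) with
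    \(\sum_I c_{I,p}\leq(1-\delta)\sum_I c_I\). Apply the induction hypothesis to
    \(Q\cap Z_p\subseteq B\) and the coefficients \(c_{I,p}\), with \(m-1\) in place of \(m\).
    It gives \(y\in Q\cap Z_p\) and frames \(J_1,\dots,J_{m-1}\) covering \(y\). The frame
    \(J_m:=J\) also covers \(y\), and \(c_If_{I,J}(y)\leq c_{I,p}\) for every \(I\). Therefore
    \[
        \sum_{I}c_I\prod_{j=1}^m f_{I,J_j}(y)
        \leq\sum_{I}c_{I,p}\prod_{j=1}^{m-1}f_{I,J_j}(y)
        \leq(1-\delta)^{m-1}\sum_{I}c_{I,p}
        \leq(1-\delta)^m\sum_{I}c_I.\qedhere
    \]
\end{proof}

\paragraph{AI Disclosure.} This proof was found and written up by Claude, an AI system, starting
from the paper \cite{GL2026}.

\end{document}
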